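# Freely floating bodies in two-dimensional shallow water: well-posedness without symmetry and with moving contact lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local well-posedness for the irrotational nonlinear shallow water equations in two horizontal dimensions, coupled with any finite number of freely floating rigid bodies. No symmetry is assumed. A body with a sloping hull has all six degrees of freedom, and its contact line is a free boundary. A body with vertical walls may surge, sway, heave and yaw. The general result is for smooth data. For vertical walls we also obtain solutions in $H^m$, $m\ge3$, with no loss of derivatives.

## 1. Introduction

### 1.1 Previous results

We study the wave–structure model of Lannes [8]. The best results known to us are the following.

* Bocchi [3] proved local well-posedness in $H^m$, $m\ge2$, for one **axisymmetric** body with vertical walls that moves **only vertically** in an axisymmetric subcritical flow. He left open horizontal motion and rotation, noting that they break the symmetry and set the contact line in motion.
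* Iguchi and Lannes [5] treated free motion and moving contact points in **one** horizontal dimension.
* In two dimensions without symmetry, they proved well-posedness in $H^m$, $m\ge3$, for irrotational flow around a **fixed** obstacle with vertical walls [6].
* For a **fixed** obstacle with a moving contact line in two dimensions, they proved **a priori estimates** in $H^m$, $m\ge3$ [7]. That paper does not construct solutions.

The recent work [2] on the Boussinesq equations is again restricted to axisymmetric vertical motion. The paper [12] derives equations with a moving contact line and names well-posedness as the next step.

### 1.2 The model

The water has density $1$. The bottom is $z=-h_*(x)$, $x\in\mathbb R^2$, with $h_*\in C_b^\infty$ and $\inf h_*>0$.

The positions of the bodies are described by local coordinates $q\in\mathbb R^n$, $n\ge0$. Their Lagrangian is $L_s=\frac12\dot q\cdot M(q)\dot q-\mathcal U(q)$, with $M,\mathcal U$ smooth and $M$ positive definite. Their undersides form a smooth graph $z=Z(q,x)$.

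The wetted undersides project onto a bounded open set $I(t)$ with smooth boundary $\Gamma(t)$. Put $E(t)=\mathbb R^2\setminus\overline{I(t)}$. Let $N$ be the unit normal pointing into $E$, $\tau$ the unit tangent, and $V$ the normal velocity of $\Gamma$. Write $[f]=f^e-f^i$ for the exterior trace minus the interior trace. Each component of $\Gamma$ is of one of two types.

* The **walls** $\Gamma^w$ are given curves depending smoothly on $q$. On them $V=\kappa(q,x)\cdot\dot q$, with $\kappa$ known.
* The **contact lines** $\Gamma^c$ are unknown.

The velocity is $v=\nabla\phi$ in $E\cup I$. Put $p=-\phi_t-\frac12|v|^2$, put $\sigma=v\cdot N-V$ on each side of $\Gamma$, and define
$$
\zeta=p/g,\quad h=h_*+\zeta,\quad P=0\quad\text{in }E;\qquad h=h_*+Z,\quad P=p-gZ\quad\text{in }I .
$$
Here $\zeta$ is the surface elevation, $h$ the depth and $P$ the surface pressure above atmospheric. The gradients of these Bernoulli relations are the shallow water momentum equations. The remaining equations are
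$$\partial_th+\operatorname{div}(hv)=0\quad\text{in }E\cup I,\tag{1}$$
$$[\phi]=0,\qquad[h\sigma]=0\quad\text{on }\Gamma,\tag{2}$$
$$[h]=0\quad\text{on }\Gamma^c,\tag{3}$$
$$\frac{d}{dt}\partial_{\dot q}L_s-\partial_qL_s=\int_IP\,\partial_qZ-\int_{\Gamma^w}\Theta\,\kappa,\qquad \Theta=\frac{[h]^2}2\Big(g-\frac{(\sigma^e)^2}{h^i}\Big).\tag{4}$$

To interpret them, let $\ell=hP+\frac12gh^2$ be the depth-integrated pressure. Differentiating $[\phi]=0$ along the interface gives $[v\cdot\tau]=[\phi_t+Vv\cdot N]=0$, hence $[p+\sigma^2/2]=0$. Together with $[h\sigma]=0$, this gives
$$P^i=g[h]+\tfrac12[\sigma^2],\qquad [\ell+h\sigma^2]=\Theta.\tag{5}$$
The first identity is the energy-conserving pressure condition of [3, 6]. The second says that the wall force is the jump of normal momentum flux. The wall term in (4) vanishes for purely vertical motion, since then $\kappa=0$.

On $\Gamma^c$, conditions (2) and (3) give continuity of the elevation, velocity and pressure, as in [7]. For a rigid body, $\int_IP\,\partial_qZ\cdot\dot q$ is the power of the pressure on the underside. Thus (4) is the Lagrangian form of the Newton–Euler equations.

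### 1.3 Results

The **data** are $q_0=q(0)$, $q_1=\dot q(0)$, the curve $\Gamma_0$, and functions $\zeta_0,\phi_0$ on $E_0$. The walls of $\Gamma_0$ are those given by $q_0$, and $\zeta_0=Z(q_0,\cdot)$ on $\Gamma_0^c$. Data or solutions are **nondegenerate** if
$$\inf_{E\cup I}h>0,\qquad(\sigma^e)^2<gh^e\ \text{ on }\Gamma,\qquad N\cdot[\nabla h]\neq0\ \text{ on }\Gamma^c.\tag{6}$$
The initial speed of $\Gamma^c$, needed in (6), is obtained by differentiating (3):
$$V=\frac{\operatorname{div}(h_0v_0)+\partial_qZ\cdot q_1}{\partial_N(\zeta_0-Z)}.$$

In Section 3 we compute from the data the $k$-th time derivative $\mathcal C_k$ of $[h\sigma]$ at $t=0$. The conditions $\mathcal C_k=0$ are the usual necessary **compatibility conditions**.

Regularity and convergence on moving domains are understood after pull-back to fixed domains (Section 2). Sobolev norms are taken separately on the two sides of $\Gamma$. A solution is **smooth** if $q$ and $\Gamma$ are smooth and $(\phi_t,\nabla\phi)\in C^\infty([0,T];H^\infty)$. Curves carry the $C^\infty$ topology, $\zeta$ and $v$ the $H^\infty$ topology, and $\phi$ that of locally uniform convergence.

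**Theorem 1.** *Let the data be nondegenerate, with $\zeta_0,\nabla\phi_0\in H^\infty(E_0)$ and $\mathcal C_k=0$ for all $k$. Then (1)–(4) has a unique smooth nondegenerate solution on some interval $[0,T]$, $T>0$.*

*If such a solution exists on a compact interval $[0,T]$, then all sufficiently close smooth compatible data also have a solution on $[0,T]$, and it depends continuously on the data.*

**Theorem 2.** *Suppose $\Gamma^c=\emptyset$ and let $m\ge3$ be an integer. Let the data be nondegenerate, with $\zeta_0,\nabla\phi_0\in H^m(E_0)$ and $\mathcal C_0=\dots=\mathcal C_{m-1}=0$. Then for some $T>0$ there is a unique nondegenerate solution with*
$$\zeta,\ v\in\bigcap_{j=0}^mC^j([0,T];H^{m-j}),\qquad q\in C^{m+1}([0,T]).$$
*If $I$ is a fixed disc and $h_*$, $Z(q,\cdot)$ and the data are radial, the same holds for $m=2$ in the class of radial solutions.*

Theorem 2 contains the main theorem of [3] and, for $n=0$, the existence and uniqueness result of [6]. To our knowledge, the following points are new.

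1. Well-posedness for freely moving bodies in two dimensions without symmetry, including horizontal motion and rotation.
2. Existence of solutions to the two-dimensional moving contact line problem. This is new even for a fixed body.
3. Subcriticality is needed only on $\Gamma$, and only for the relative normal velocity. In [3, 7] it is assumed throughout $E$.

With contact lines we work in $H^\infty$, and do not claim existence at the $H^3$ level of the estimates in [7].

**Method.** We use Luke's variational principle [9]; see [10, 12] for Lagrangian descriptions of floating bodies. Its Hessian is symmetric, which controls the fluid–solid coupling. Moving $\Gamma^c$ while keeping the Eulerian fields fixed affects only equation (3), up to terms that vanish on solutions. This is a form of Alinhac's good unknown [1], and the corresponding decoupling for a fixed body appears in [7]. It gives an approximate inverse of the linearized operator, which suffices for a Nash–Moser scheme in the manner of Zehnder [11]. Higher estimates come from time differentiation and elliptic regularity, as in [4].

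We use without proof the Sobolev embedding, product, trace and lifting theorems, the interpolation and Moser inequalities, and Borel's lemma. We also use elliptic regularity for Dirichlet and transmission problems with piecewise smooth coefficients.

## 2. The equations on a fixed domain

### 2.1 Charts

Let $r$ be the signed distance to $\Gamma_0$, positive in $E_0$. Let $\pi$ be the projection onto $\Gamma_0$ and $N_0$ its normal. Choose a cutoff $\chi$ supported in a tubular neighbourhood of $\Gamma_0$ and equal to $1$ near $\Gamma_0$. Let $\Xi_t$ be the flow of a field $\xi\in C_c^\infty(\mathbb R^2)$ tangent to $\Gamma_0$. Set
$$X(t,y)=\Xi_ty+\varrho(t,\pi y)\,e(t,y),\qquad e(t,y)=\chi(y)N_0(\Xi_t\pi y),$$
where $\varrho$ is determined by $X(t,\Gamma_0)=\Gamma(t)$. On $\Gamma_0^w$, $\varrho$ is a given smooth function of $(t,q,s)$, $s\in\Gamma_0^w$. On $\Gamma_0^c$ it is an unknown $\gamma(t,s)$.

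The unknowns are now $U=(\psi,q,\gamma)$, where $\psi=\phi\circ X$. We allow $\psi$ to jump across $\Gamma_0$, and often omit composition with $X$ from the notation. Call $U$ **admissible** if $X(t,\cdot)$ is a diffeomorphism and, uniformly,
$$h>0,\qquad|v-X_t|^2<gh\ \text{ in }E_0,\qquad e\cdot[\nabla h]\ne0\ \text{ on }\Gamma_0^c.\tag{7}$$

For nondegenerate data, $\xi$ can be chosen so that (7) holds at $t=0$. Indeed, at that time $X=\mathrm{id}$ and $v-X_t=a-\xi$, where $a=v_0-\chi\,(VN_0)\circ\pi$. The field $a$ is continuous, tends to $0$ at infinity, and has normal component $\sigma^e$ on $\Gamma_0$. Remove its normal component with a cutoff in a thin neighbourhood of $\Gamma_0$. By (6), this changes $a$ by uniformly less than $\sqrt{gh_0}$. Now take for $\xi$ a smooth, compactly supported, tangent field uniformly close to the result.

### 2.2 Variational structure

At fixed $x$ we have $d\ell=h\,dp+P\,dZ$. With $J=\det\nabla X$, define
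$$\Lambda=J\ell+h_*(y)\psi_t-\tfrac12gh_*(y)^2\ \text{ in }E_0,\qquad\Lambda=J\ell+\partial_t(Jh\psi)\ \text{ in }I_0,$$
and $\mathcal L=L_s+\int\Lambda\,dy$. The terms added to $J\ell$ do not affect the Euler–Lagrange equations. They make $\Lambda$ vanish quadratically at infinity and remove $\psi_t$ from $\Lambda$ in $I_0$. For given $\gamma$, the density is therefore a smooth function $\Lambda(t,y,z)$ on each side, where from now on
$$z=(\psi_t,\nabla\psi,q,\dot q)\ \text{ in }E_0,\qquad z=(\psi,\nabla\psi,q,\dot q)\ \text{ in }I_0.$$
Outside a compact set of $y$, it does not depend on $t,q,\dot q,\gamma$.

Write $\mathbf F=(h,hv)$ and $\operatorname{Div}\mathbf F=\partial_th+\operatorname{div}(hv)$. Define the residual $R(U)=(R_1,\dots,R_5)$ by
$$
\begin{aligned}
R_1&=\Lambda_\psi-\partial_t\Lambda_{\psi_t}-\operatorname{div}\Lambda_{\nabla\psi}=J\operatorname{Div}\mathbf F&&\text{in }E_0\cup I_0,\\
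R_2&=-N_0\cdot[\Lambda_{\nabla\psi}]=|\partial_sX|\,[h\sigma]&&\text{on }\Gamma_0,\\
R_3&=\mathcal L_q-\tfrac d{dt}\mathcal L_{\dot q},\\
R_4&=[\psi]&&\text{on }\Gamma_0,\\
R_5&=[h]&&\text{on }\Gamma_0^c .
\end{aligned}
$$
Let $\mathcal N$ be the left side of (4) minus its right side.

Write $f\equiv0$ if $f$ is a linear combination of the $R_i$ and their derivatives, or a trace or spatial integral of such a combination. The coefficients must be smooth functions of $t,y$ and finitely many derivatives of $U$.

**Lemma 3.** *We have $R_3+\mathcal N\equiv0$, and this relation involves only $R_1,R_2,R_4$. In particular, $R(U)=0$ is equivalent to (1)–(4).*

*Proof.* Vary $q$ by a compactly supported $\omega(t)$, keeping $\psi$ and $\gamma$ fixed. The chart moves by $Y=\partial_qX\,\omega$, which is supported near the walls and has $Y\cdot N=\kappa\cdot\omega$. The Eulerian potential changes by $-v\cdot Y$. Compute the variation of $\int L_s\,dt+\iint\ell\,dx\,dt$ in Eulerian variables and integrate by parts. This gives
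$$R_3\cdot\omega=-\mathcal N\cdot\omega-\int_{E\cup I}(\operatorname{Div}\mathbf F)\,v\cdot Y-\int_{\Gamma^w}\big([h\sigma v]\cdot Y+([\ell]-\Theta)\,Y\cdot N\big).\tag{8}$$
The jumps $[v\cdot\tau]$ and $[\phi_t+Vv\cdot N]$ are combinations of derivatives of $R_4$. Hence $[h\sigma v]\equiv[h\sigma^2]N$, and the calculation leading to (5) gives $[\ell+h\sigma^2]\equiv\Theta$. ∎

For a function $\eta(t,s)$ on $\Gamma_0^c$, extended by zero to the walls, put
$$\delta X=(\eta\circ\pi)\,e,\qquad\mathcal G\eta=(v\cdot\delta X,\,0,\,\eta).$$

**Lemma 4.** *For smooth admissible $U$,*
$$DR(U)\,\mathcal G\eta=\big(Q_1,Q_2,Q_3,Q_4,\ \eta\,e\cdot[\nabla h]\big).$$
*Each $Q_i$ is a linear differential expression in $\eta$, or the integral of one, whose coefficients are $\equiv0$.*

*Proof.* Extend $\phi^e$ and $\phi^i$ smoothly across $\Gamma^c(t)$. Then $\mathcal G\eta$ is the variation obtained by changing $\gamma$ and keeping these two functions and $q$ fixed. This gives the fifth component, and
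$$Q_1=\delta J\operatorname{Div}\mathbf F+J\,\delta X\cdot\nabla\operatorname{Div}\mathbf F,$$
which has the stated form.

On $\Gamma^c$ we have $[h]\equiv0$ and $[v\cdot N]=([h\sigma]-[h]\sigma^e)/h^i\equiv0$. Using also the derivatives of $R_4$, we get
$$[v]\equiv0,\qquad[\phi_t]\equiv0,\qquad[\mathbf F]\equiv0,\qquad P^i=g[h]-[p]\equiv0.$$
This settles $Q_4=\delta X\cdot[v]$. In (8), only the domain of the pressure integral in $\mathcal N$ changes. So $Q_3=\int_{\Gamma^c}P^i\,\partial_qZ\;\delta X\cdot N$, which also has the stated form.

Finally, $R_2=|\partial_sX|\,\mathbf n\cdot[\mathbf F]$ with $\mathbf n=(-V,N)$. Therefore
$$Q_2=\delta(|\partial_sX|\mathbf n)\cdot[\mathbf F]+|\partial_sX|\,\mathbf n\cdot[\delta X\cdot\nabla\mathbf F].\tag{9}$$
The only term still to be checked is $\mathbf n\cdot[\partial_N\mathbf F]$. The space-time fields $T_a=\partial_a-\mathbf n_a\partial_N$, $a=0,1,2$, are tangent to the moving interface. Hence
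$$\mathbf n\cdot[\partial_N\mathbf F]=[\operatorname{Div}\mathbf F]-\sum_aT_a[\mathbf F^a]\equiv0.\qquad∎$$

## 3. Compatibility conditions

Call a function **flat** if it vanishes to infinite order at $t=0$. In this section, a subscript $k$ on $\psi,q,\gamma,X$ denotes $\partial_t^k$ at $t=0$.

**Lemma 5.** *Smooth nondegenerate data determine a unique Taylor series of $U$ at $t=0$ for which $R_1,\mathcal N,R_4,R_5$ are flat. Its coefficients depend continuously on the data, and $\psi_k\in H^\infty$ for $k\ge1$.*

*Proof.* The exterior equation is
$$\phi_{tt}+2v\cdot\nabla\phi_t+v\cdot(\nabla^2\phi)v-gh\Delta\phi=g\,v\cdot\nabla h_*.\tag{10}$$
With $\phi_t(0)=-g\zeta_0-\frac12|v_0|^2$, it determines the whole Eulerian Taylor series of $\phi^e$ on $\overline{E_0}$.

Let $k\ge0$. Suppose that $q_j$ is known for $j\le k$, and $\gamma_j,\psi_j^i$ for $j<k$. The coefficient $\gamma_0$ is given. For $k\ge1$, the equation $\partial_t^kR_5(0)=0$ determines $\gamma_k$, which appears multiplied by $e\cdot[\nabla h]\ne0$. Thus $X_k$ and $\psi_k^e$ are known.

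The interior equation is $\operatorname{div}(h\nabla\phi)=-\partial_qZ\cdot\dot q$. Its pull-back involves no time derivative of $X$. So $\partial_t^kR_1(0)=0$ and $\partial_t^kR_4(0)=0$ form a Dirichlet problem for $\psi_k^i$. Its solution is a known function plus $q_{k+1}\cdot\Psi$, where
$$-\operatorname{div}(h\nabla\Psi)=\partial_qZ\ \text{ in }I,\qquad\Psi=0\ \text{ on }\Gamma.\tag{11}$$

For $k=0$, $q_1$ is given. For $k\ge1$, use $P=-\psi_t+X_t\cdot v-\frac12|v|^2-gZ$ and the fact that $\Theta$ does not involve $\phi^i$. The equation $\partial_t^{k-1}\mathcal N(0)=0$ becomes
$$(M+M_a)\,q_{k+1}=\text{known},\qquad\omega\cdot M_a\omega=\int_Ih\,|\nabla(\omega\cdot\Psi)|^2\ge0 .$$
Here $M_a$ is the added mass of [8]. This determines $q_{k+1}$ and then $\psi_k^i$. Every step is continuous in the data. ∎

Define $\mathcal C_k=\partial_t^k([h\sigma]\circ X)|_{t=0}$ from this series, using the chart with $\xi=0$. The vanishing of $\mathcal C_0,\dots,\mathcal C_k$ does not depend on the chart. Lemma 5 applies equally when the chart is based on a curve close to the initial one.

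If $\Gamma^c=\emptyset$, the recursion also makes sense for data in $H^m$, $m\ge2$. By the product and trace theorems and elliptic regularity, it gives continuous maps from the data to
$$\partial_t^kz(0)\in H^{m-k}\quad(k\le m),\qquad\mathcal C_k\in H^{m-k-1/2}(\Gamma_0)\quad(k\le m-1).\tag{12}$$

The next lemma produces many compatible data. We also need it for Theorem 2.

**Lemma 6.** *Take smooth nondegenerate data and $a\in C^\infty(\Gamma_0)$, and put $c=\sqrt{gh^e_0}$ on $\Gamma_0$.*

*(i) If $\Gamma^c=\emptyset$, adding $ar+O(r^2)$ to $\phi_0$ adds $h_0^ea$ to $\mathcal C_0$.*

*(ii) Let $k\ge1$. If $\Gamma^c\neq\emptyset$, assume that $k\ge2$ and $\mathcal C_0=\mathcal C_1=0$. Add to $\phi_0$ and $\zeta_0$, respectively,*
$$\frac{a\,r^{k+1}}{(k+1)!}+O(r^{k+2}),\qquad\frac cg\,\frac{a\,r^k}{k!}+O(r^{k+1}).$$
*This leaves $\mathcal C_0,\dots,\mathcal C_{k-1}$ unchanged and adds $(-1)^k\frac cg(c+\sigma^e)^{k+1}a$ to $\mathcal C_k$.*

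*(iii) Let $m\ge2$ and $\mathcal C_0=\dots=\mathcal C_{m-1}=0$. Then all $\mathcal C_k$ can be made to vanish by a smooth change of $(\phi_0,\zeta_0)$ that is supported near $\Gamma_0$ and arbitrarily small in $H^{m+1}\times H^m$.*

*Proof.* In (i), the trace of $\phi_0$ is unchanged, so only $v^e\cdot N$ changes.

For (ii), let $\phi'$ be the change in the exterior Taylor series. By (10), it vanishes to order $k+1$ at $t=r=0$. Its leading homogeneous part solves $((\partial_t+v_0\cdot N\,\partial_r)^2-c^2\partial_r^2)\phi'=0$. In view of its initial data, this part equals
$$\frac{a\,\big(r-(v_0\cdot N+c)t\big)^{k+1}}{(k+1)!}.$$

Form a trial series from the new $\phi^e$, the old Eulerian $\phi^i$ and the old $q$, with contact lines defined by (3). These lines move by $O(t^k)$. If they are present, the old series has $[v],[\mathbf F]=O(t^2)$ and $\mathbf n\cdot[\nabla\mathbf F]=O(t)$ on them, by the proof of Lemma 4. Hence the trial series has $R_1,R_5$ flat, $R_4=O(t^{k+1})$ and $\mathcal N=O(t^k)$.

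By the recursion, the trial series has the correct coefficients $\psi_j^i$ for $j\le k$, and $q_j,\gamma_j$ for $j\le k+1$. So it can be used to compute the new $\mathcal C_0,\dots,\mathcal C_k$. By (9), the displacement of the contact lines changes $R_2$ by $O(t^{k+1})$, plus a quadratic remainder $O(t^{2k-1})$. Neither contributes. Since $r=Vt+O(t^2)$ on $\Gamma(t)$, the contribution of $\phi'$ to $[h\sigma]$ is
$$\Big(\frac cg\sigma^e+h_0^e\Big)\,a\,\frac{(-(c+\sigma^e)t)^k}{k!}+O(t^{k+1}).$$
As $h_0^e=c^2/g$, this proves (ii).

For (iii), note that $c+\sigma^e>0$ by (6). Apply (ii) successively for $k=m,m+1,\dots$, multiplying the leading terms by a cutoff to $r<\varepsilon_k$. The $k$-th correction is $O(\varepsilon_k^{1/2})$ in $H^{k+1}\times H^k$. Choose $\varepsilon_k$ so that this norm is at most $2^{-k}\varepsilon$. The sum then converges in $H^\infty$ and has the required properties. ∎

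## 4. The linearized problem

### 4.1 Two basic estimates

Freeze $\gamma$ and consider variations $W=(w,\omega)$ of $(\psi,q)$. Let
$$\mathcal V=H^1(\mathbb R^2)\times\mathbb R^n,\qquad\mathcal H=L^2(E_0)\times\mathbb R^n.$$
The norm $|\cdot|$ of $\mathcal H$ is a seminorm on $\mathcal V$.

Write the second differential of $\mathcal L$ in the direction $(W,\dot W)$ as
$$\mathfrak a(\dot W,\dot W)+2\mathfrak b(\dot W,W)-\mathfrak c(W,W),$$
with $\mathfrak a$ and $\mathfrak c$ symmetric. Since $\Lambda$ does not contain $\psi_t$ in $I_0$,
$$|\mathfrak a(W,W')|\le C|W||W'|,\quad|\mathfrak b(W,W')|\le C|W|\|W'\|_{\mathcal V},\quad|\mathfrak c(W,W')|\le C\|W\|_{\mathcal V}\|W'\|_{\mathcal V}.\tag{13}$$

The quantity $p=-\psi_t+X_t\cdot v-\frac12|v|^2$ is affine in $(\psi_t,\dot q)$, and $\Lambda$ is affine in $\dot q$ in $I_0$. Therefore
$$\mathfrak a(W,W)=\omega\cdot M\omega+\frac1g\int_{E_0}J\,(w-v\cdot\partial_qX\,\omega)^2.$$
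The part of $\mathfrak c$ quadratic in $w$ is $\int A\nabla w\cdot\nabla w$, where $A=-\Lambda_{\nabla\psi\nabla\psi}$. With $v'=(\nabla X)^{-T}\nabla w$,
$$A\nabla w\cdot\nabla w=J\Big(h|v'|^2-\frac{\mathbf 1_{E_0}}{g}\big((v-X_t)\cdot v'\big)^2\Big).$$
By (7), $A$ is uniformly positive definite. All other terms of $\mathfrak c$ contain a factor $\omega$. Using Poincaré's inequality $\|w\|_{L^2(I_0)}\le C(\|\nabla w\|_{L^2}+\|w\|_{L^2(E_0)})$, we obtain
$$\mathfrak a(W,W)\ge c_0|W|^2,\qquad\mathfrak c(W,W)+C_*|W|^2\ge c_0\|W\|_{\mathcal V}^2.\tag{14}$$

The weak form of $-D(R_1,R_2,R_3)W$ is
$$\mathbf LW=\frac d{dt}\big(\mathfrak a(\dot W,\cdot)+\mathfrak b(\cdot,W)\big)-\mathfrak b(\dot W,\cdot)+\mathfrak c(W,\cdot).$$

**Lemma 7.** *Suppose the forms satisfy (13) and (14), and their time derivatives satisfy (13) with constant $C_1$. Let $W,\dot W,G_1,G_2$ be Lipschitz in time with values in $\mathcal V,\mathcal H,\mathcal H',\mathcal V'$, respectively, and let $\mathbf LW=\dot G_1+G_2$. Put*
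$$\mathcal E=|\dot W|+\|W\|_{\mathcal V},\qquad\mathcal S=(1+C_1)\mathcal E^2+\|\dot G_1\|_{\mathcal H'}^2+\|\dot G_2\|_{\mathcal V'}^2,$$
$$\mathfrak E=\tfrac12\mathfrak a(\dot W,\dot W)+\tfrac12\mathfrak c(W,W)+\tfrac12C_*|W|^2-\langle G_2,W\rangle.$$
*Then $|\dot{\mathfrak E}|\le C\mathcal S$, and for $t\le1$,*
$$\mathcal E(t)^2\le C\Big(\mathcal E(0)^2+\|G_2(0)\|_{\mathcal V'}^2+\int_0^t\mathcal S\Big).$$

*Proof.* Test the equation with $\dot W$. The two terms $\mathfrak b(\dot W,\dot W)$ cancel, leaving
$$\dot{\mathfrak E}=-\tfrac12\dot{\mathfrak a}(\dot W,\dot W)-\dot{\mathfrak b}(\dot W,W)+\tfrac12\dot{\mathfrak c}(W,W)+C_*(W,\dot W)_{\mathcal H}+\langle\dot G_1,\dot W\rangle-\langle\dot G_2,W\rangle.$$
Integrate in time, and use (14) and $\|G_2(t)\|\le\|G_2(0)\|+\int_0^t\|\dot G_2\|$. ∎

**Lemma 8.** *Let $l\ge1$ and let $A$ be bounded and uniformly positive definite. Suppose $[w]=0$, $\nabla w$ and $B$ are piecewise $H^l$, $F$ is piecewise $H^{l-1}$, and $\operatorname{div}B=F$ in $\mathcal D'(\mathbb R^2)$. Then*
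$$\|\nabla w\|_{H^l}\le C\Big(\sum_{|\beta|=l}\|\partial_y^\beta B-A\nabla\partial_y^\beta w\|_{L^2}+\|(F,B,\nabla w)\|_{H^{l-1}}\Big).$$
*The constant depends only on $l$, $\Gamma_0$ and the upper and lower bounds of $A$.*

*Proof.* Flatten $\Gamma_0$ locally, transforming $B$ as a flux. The errors are bounded by the last norm. Let $\chi_1$ be a cutoff in the coordinate patch.

If $\partial^\beta$ is tangential of order $l$, then $\partial^\beta w$ is $H^1$ across the interface. Test $\operatorname{div}\partial^\beta B=\partial^\beta F$ with $\chi_1^2\partial^\beta w$ and move one derivative off $F$. Positivity of $A$ bounds $\chi_1\nabla\partial^\beta w$.

For $|\alpha|=l-1$, the equation on each side bounds $A:\nabla^2\partial^\alpha w$ in $L^2$. Solve for $\partial_r^2\partial^\alpha w$ and use induction on the number of normal derivatives. Away from $\Gamma_0$, the testing argument applies to every $\beta$. ∎

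### 4.2 An approximate inverse

Fix a smooth admissible $U^a$ on $[0,T_0]$, $T_0\le1$, such that $R(U^a)$ is flat. For $T\le T_0$, let $\|\cdot\|_k$ denote the space-time $H^k$ norm over $(0,T)$, summed over all components. From now on, flat functions are required to have all these norms finite.

Flat functions extend by zero to $(-\infty,T]$. Their Sobolev, interpolation and Moser inequalities are therefore uniform in $T$. **All constants in this subsection are independent of $T$.**

For flat $u$, put $\Phi(u)=R(U^a+u)$, which is again flat.

**Proposition 9.** *There are an integer $d$, a number $\delta\in(0,1]$, and linear operators $\mathcal T(u)$ on flat functions with the following properties. If $u,\tilde u,f$ are flat and $\|u\|_{2d}\le\delta$, then*

*(a) $\|\Phi(u)\|_k\le C_k(1+\|u\|_{k+d})$ and $\|\Phi'(u)\tilde u\|_0\le C\|\tilde u\|_d$;*

*(b) $\|\Phi(u+\tilde u)-\Phi(u)-\Phi'(u)\tilde u\|_k\le C\|\tilde u\|_{k+d}^2$ for $k\le d$, provided $\|u+\tilde u\|_{2d}\le\delta$;*

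*(c) $\|\mathcal T(u)f\|_k\le C_k(\|f\|_{k+d}+\|u\|_{k+d}\|f\|_d)$;*

*(d) $\|\Phi'(u)\mathcal T(u)f-f\|_0\le C\|\Phi(u)\|_d\|f\|_d$.*

*Proof.* For $d$ large and $\delta$ small, $U=U^a+u$ is uniformly admissible. The map $R$ is built from smooth functions of finitely many derivatives, traces and spatial integrals. So (a) and (b) follow from the Moser inequalities and Taylor's formula.

We first solve
$$D(R_1,\dots,R_4)(W,0)=(f_1,\dots,f_4)\tag{15}$$
with an estimate of the form (c). Subtracting a fixed linear lifting of the jump $f_4$ reduces us to $f_4=0$, at the cost of a fixed number of derivatives. Then (15) reads $\mathbf LW=\mathbf f$, where
$$\langle\mathbf f,(w',\omega')\rangle=-\int f_1w'-\int_{\Gamma_0}f_2w'-f_3\cdot\omega'.$$

For a large fixed $d_0$, put
$$K_j=1+\|u\|_{j+d_0},\qquad\mathcal F_k=\|f\|_{k+d_0}+K_k\|f\|_{d_0}.$$
The coefficients of the forms have piecewise $C^{j+1}$ norms at most $C_jK_j$. Interpolation gives
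$$K_j\mathcal F_k\le C_{j,k}\,\mathcal F_{j+k}.\tag{16}$$

*Step 1: existence and time derivatives.* Use Galerkin's method on finite spans of Hermite functions, times $\mathbb R^n$. The union of these spaces is dense in $\mathcal V$. By analyticity, a combination of Hermite functions that vanishes on $E_0$ is zero. Hence $\mathfrak a$ is positive definite on each space, and the Galerkin system is a regular linear ODE. Its solution with zero data is smooth and flat.

Differentiating $k$ times gives $\mathbf LW^{(k)}=\dot G_1+G_2$ on the Galerkin space, with
$$G_1=-\sum_{j=1}^k\binom kj\Big(\mathfrak a^{(j)}(W^{(k+1-j)},\cdot)+\mathfrak b^{(j)}(\cdot,W^{(k-j)})\Big),$$
$$G_2=\mathbf f^{(k)}+\sum_{j=1}^k\binom kj\Big(\mathfrak b^{(j)}(W^{(k+1-j)},\cdot)-\mathfrak c^{(j)}(W^{(k-j)},\cdot)\Big).$$
Let $\mathcal E_k=|W^{(k+1)}|+\|W^{(k)}\|_{\mathcal V}$. Then
$$\|\dot G_1\|_{\mathcal H'}+\|\dot G_2\|_{\mathcal V'}\le C_k\Big(\|\mathbf f^{(k+1)}\|_{\mathcal V'}+\mathcal E_k+\sum_{i<k}K_{k-i}\mathcal E_i\Big).$$
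Lemma 7, Gronwall's inequality, (16) and induction on $k$ give
$$\sup_t\mathcal E_k\le C_k\mathcal F_k.\tag{17}$$
A weak limit is a solution $W\in C^\infty([0,T];\mathcal V)$ that vanishes to infinite order at $0$ and satisfies (17). It is unique by Lemma 7.

*Step 2: space derivatives.* Testing with $(w',0)$ gives $\operatorname{div}(A\nabla w+G)=F$ in $\mathcal D'(\mathbb R^2)$. Here $f_2$ has been absorbed by a fixed lifting to a vector field on $I_0$. Apart from data terms:

* $G$ is linear in $\mathbf 1_{E_0}w_t$, $\omega$ and $\dot\omega$;
* $F$ is linear in $\mathbf 1_{E_0}(w_{tt},\nabla w_t,w_t,\nabla w)$, $\omega$, $\dot\omega$ and $\ddot\omega$.

If all time derivatives of $w$ are piecewise $H^l$, transmission regularity shows, successively in $k$, that each $\partial_t^kw$ is piecewise $H^{l+1}$. So all the quantities $M_{k,l}=\sup_t\|\partial_t^kw\|_{H^{l+1}}$ are finite.

For $l\ge1$, apply Lemma 8 to $\partial_t^kw$ and $B=\partial_t^k(A\nabla w+G)$. Expand by Leibniz's rule. Use (16) and (17) for the terms containing $\omega$, and for pure time derivatives of $w$ in $L^2(E_0)$. This gives
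$$M_{k,l}\le C\mathcal F_{k+l}+C\sum K_jM_{k',l'}.$$
The sum is over $j+k'+l'\le k+l$ with either $l'<l$, or $l'=l$ and $k'<k$. By (17), $M_{k,0}\le C\mathcal F_k$. Induction on $l$ and then on $k$, using (16), gives $M_{k,l}\le C\mathcal F_{k+l}$. This is the required estimate for (15).

*Step 3: the contact line.* With $W$ solving (15), define
$$\eta=\frac{f_5-DR_5(W,0)}{e\cdot[\nabla h]},\qquad\mathcal T(u)f=(W,0)+\mathcal G\eta.$$
After increasing $d$, the Moser inequalities give (c). By Lemma 4,
$$\Phi'(u)\mathcal T(u)f-f=(Q_1,Q_2,Q_3,Q_4,0).$$
The right side is bilinear in $\Phi(u)$ and $\eta$ and involves a fixed number of derivatives. This gives (d). ∎

## 5. Proof of Theorem 1

**Proposition 10.** *There is $\varepsilon_0>0$, depending only on $d,\delta$ and the constants of Proposition 9, such that $\|\Phi(0)\|_0\le\varepsilon_0$ implies that $\Phi(u)=0$ has a flat solution. With those constants fixed, every norm $\|u\|_k$ tends to $0$ as $\|\Phi(0)\|_0\to0$.*

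*Proof.* We need smoothing operators that preserve flatness. Let $\rho$ have Laplace transform
$$\hat\rho(\lambda)=c_1\int_\lambda^\infty\exp(-s^{1/2}-s^{-1/2})\,ds,\qquad\operatorname{Re}\lambda\ge0,$$
normalized by $\hat\rho(0)=1$. This function decays rapidly, and $1-\hat\rho$ vanishes to infinite order at $0$. So $\rho$ is a Schwartz function supported in $[0,\infty)$, with integral $1$ and all higher moments zero.

Let $S_\theta$ be convolution in time with $\theta\rho(\theta t)$, composed with a smooth spatial frequency cutoff at scale $\theta$. For functions on $E_0$ and $I_0$, extend to $\mathbb R^2$ first and restrict afterwards. The operator $S_\theta$ uses only past values and preserves flatness. Uniformly in $T$, for $j,k\ge0$ and $\theta\ge1$,
$$\|S_\theta u\|_{k+j}\le C\theta^j\|u\|_k,\qquad\|(1-S_\theta)u\|_k\le C\theta^{-j}\|u\|_{k+j}.$$

Put $\mu=6d+3$ and $\lambda=3\mu+6$. For a large $\theta_0\ge2$, define
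$$\theta_{\nu+1}=\theta_\nu^{4/3},\qquad u_0=0,\qquad\tilde u_\nu=-\mathcal T(u_\nu)\Phi(u_\nu),\qquad u_{\nu+1}=u_\nu+S_{\theta_\nu}\tilde u_\nu.$$
Assuming $\|\Phi(0)\|_0\le\theta_0^{-\lambda}$, we prove by induction that
$$\|u_\nu\|_{2d}\le\delta,\qquad\|\Phi(u_\nu)\|_0\le\theta_\nu^{-\lambda}.\tag{18}$$
The constants below are independent of $\nu$ and $\theta_0$.

Suppose (18) holds up to $\nu$. By (a) and (c), for $k\ge2d$ and $i\le\nu$,
$$1+\|u_{i+1}\|_k\le C_k\theta_i^{2d}(1+\|u_i\|_k).$$
We have $\theta_{i+1}^\mu=\theta_i^{\mu+2d+1}$, and $\prod_i\max(1,C_k/\theta_i)$ is bounded uniformly in $\theta_0\ge2$. Hence $1+\|u_\nu\|_k\le C_k'\theta_\nu^\mu$ for every $k$. By (a), every norm of $\Phi(u_\nu)$ is also $O(\theta_\nu^\mu)$.

Interpolate between (18) and a sufficiently high norm, and then use (c). For every $k$ we obtain
$$\|\Phi(u_\nu)\|_k\le C_k\theta_\nu^{1-\lambda},\qquad\|\tilde u_\nu\|_k\le C_k\theta_\nu^{\mu+1-\lambda}=C_k\theta_\nu^{-2\mu-5}.\tag{19}$$
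Summing the increments gives $\|u_{\nu+1}\|_k\le C_k/\theta_0$. This proves the first part of (18) at step $\nu+1$ if $\theta_0$ is large.

For the second part, write
$$\Phi(u_{\nu+1})=\big(\Phi(u_\nu)+\Phi'(u_\nu)\tilde u_\nu\big)-\Phi'(u_\nu)(1-S_{\theta_\nu})\tilde u_\nu+\text{Taylor remainder}.$$
Estimate the first term by (d), the second by (a) and the smoothing inequality with $j=2\mu+5$, and the third by (b). With (19), this gives
$$\|\Phi(u_{\nu+1})\|_0\le C\theta_\nu^{-4\mu-10}=C\theta_\nu^{-2}\,\theta_{\nu+1}^{-\lambda}.$$
The induction closes for large $\theta_0$.

By (19), $u_\nu$ converges in every norm to a flat solution $u$ with $\|u\|_k\le C_k/\theta_0$. As $\|\Phi(0)\|_0\to0$, we may let $\theta_0\to\infty$. ∎

**Existence.** Choose the chart as in Section 2.1. By Borel's lemma, there is a smooth $U^a$ with the Taylor series of Lemma 5. It is admissible on some interval $[0,T_0]$.

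The compatibility conditions make $R_2(U^a)$ flat. Lemma 3 then makes $R_3(U^a)$ flat, so $R(U^a)$ is flat. The norm $\|\Phi(0)\|_0$ over $(0,T)$ tends to $0$ with $T$, while $\varepsilon_0$ is independent of $T$. For small $T$, Proposition 10 gives a solution $U^a+u$ with the prescribed data. Since $X_t\cdot N=V$, admissibility implies (6).

**Uniqueness.** Let $U$ and $U+u$ be solutions with the same data, written in the same chart for a short time. By Lemma 5, $u$ is flat. Take $U^a=U$, so that $\Phi(0)=\Phi(u)=0$. By (d), $\mathcal T(0)$ is a right inverse of $\Phi'(0)$.

The operator $\Phi'(0)$ is also injective on flat functions. Indeed, suppose it annihilates $(W,\eta)$. By Lemma 4, $(W,\eta)-\mathcal G\eta$ solves (15) with zero right side, so it vanishes. The fifth equation then gives $\eta=0$, and hence $W=0$.

Thus $u=-\mathcal T(0)\big(\Phi(u)-\Phi'(0)u\big)$. For small $T$, (b), (c) and interpolation give
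$$\|u\|_0\le C\|u\|_{2d}^2\le C\|u\|_0\|u\|_{4d}.$$
Since $\|u\|_{4d}\to0$ as $T\to0$, we get $u=0$ for a short time. Restarting at the last time of agreement proves uniqueness on the common interval of existence.

**Continuous dependence.** Each time in $[0,T]$ has a neighbourhood on which the given solution $U$ is admissible in a single chart. By compactness, it suffices to treat one closed interval of length at most $1$ with this property.

Let a sequence of compatible data converge to the data of $U$. By Lemma 5, their Taylor coefficients converge to those of $U$. The map from smooth functions to Taylor series is a continuous linear surjection of Fréchet spaces, hence open. So these series are realized by functions $U_\nu^a\to U$.

Then $R(U_\nu^a)$ is flat and tends to $0$, and the constants of Proposition 9 are uniform for large $\nu$. Proposition 10 gives solutions $U^a_\nu+u_\nu$ on the whole interval, with $u_\nu\to0$ in every norm. This completes the proof of Theorem 1. ∎

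**Example.** Take bodies in a nondegenerate equilibrium, and a smooth wave $(\zeta_0,\phi_0)$ that vanishes near $\Gamma_0$. These data are compatible. For any prescribed $T$, Theorem 1 solves the full interaction on $[0,T]$ if the wave is small enough.

## 6. Proof of Theorem 2

Now $U=(\psi,q)$. Fix a chart that is admissible for the given data. In the radial case take $\xi$ radial, by averaging over $O(2)$.

Let $z^0$ be the initial value of $z$. Choose $\varepsilon\le1$ so that admissibility, (13) and (14) hold uniformly on the convex set
$$|t|\le\varepsilon,\qquad\|z-z^0\|_{L^\infty}\le\varepsilon.\tag{20}$$
To shorten formulas, absorb $L_s$ into $\Lambda$ by multiplying it by a fixed bump function of integral $1$.

### Step 1. Smooth compatible approximations

Keep $q_0$ and $q_1$, and extend and mollify $(\phi_0,\zeta_0)$. The error tends to $0$ in $H^{m+1}\times H^m$. By (12), the resulting $\mathcal C_k$ tend to $0$ in $H^{m-k-1/2}(\Gamma_0)$ for $k<m$.

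Remove them successively by Lemma 6(i) and (ii). At step $k$, the required amplitude $a$ is smooth, and both $a$ and $ca$ tend to $0$ in $H^{m-k-1/2}(\Gamma_0)$. The trace lifting theorem therefore gives smooth corrections that tend to $0$ in $H^{m+1}\times H^m$. Finally, apply Lemma 6(iii).

We obtain smooth data, compatible to all orders, that converge to the given data. Let $U^\nu$ be the solutions given by Theorem 1. In the radial case the construction preserves symmetry, and the $U^\nu$ are radial by uniqueness.

### Step 2. Uniform estimates

Consider a smooth solution satisfying (20). For space-time multi-indices $\alpha$, put
$$\mathcal D_k(t)=\sum_{|\alpha|\le k}\|\partial^\alpha z(t)\|_{L^2},\qquad r_0=\Lambda_z,\qquad r_\alpha=\partial^\alpha(\Lambda_z)-\Lambda_{zz}\partial^\alpha z\quad(\alpha\ne0).$$
The components $q,\dot q$ are measured by their absolute values. We claim that for $|\alpha|\le k$,
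$$\|r_\alpha\|_{L^2}+\|\partial_tr_\alpha\|_{L^2}\le\begin{cases}C(\mathcal D_m),&k=m,\\ C(\mathcal D_{k-1})(1+\mathcal D_k),&k>m.\end{cases}\tag{21}$$

By the chain rule, these functions are sums of products $\partial^{\alpha_1}z\cdots\partial^{\alpha_b}z$ with bounded coefficients, where $1\le|\alpha_i|\le k$ and $\sum|\alpha_i|\le k+1$. A term with no factor coming from $\psi$ is $O(|\psi_t|+|\nabla\psi|)$ outside a compact set, so it is square integrable. Terms with $b\le1$ obey (21).

For $b\ge2$ we use the two-dimensional product rule. If several functions have all space-time derivatives of order at most $\mu$ in $L^2$, where $\mu\ge2$, then any product of their derivatives of total order at most $\mu$ is in $L^2$.

* For $k=m$, apply the rule to $\partial z$ with $\mu=m-1$.
* For $k>m$, a product of first derivatives is bounded by $C(\mathcal D_m)$. In any other product, view one factor as a derivative of $\partial^2z$ and the rest as derivatives of $\partial z$. Apply the rule with $\mu=k-2$.

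In the radial case, $\mu\ge1$ suffices in $E_0$, because radial $H^1(E_0)$ functions are bounded. In $I$, the potential is explicit: $\phi=\phi^e|_\Gamma+\dot q\cdot\Psi(q,x)$, with $\Psi$ as in (11). Hence $|\partial^\alpha z|\le C(\mathcal D_2)$ in $I_0$ for $|\alpha|\le2$. This covers the remaining cases $k=2,3$ when $m=2$, and proves (21). In all cases we also have $\|\partial z\|_{L^\infty}\le C(\mathcal D_m)$.

Differentiate the Euler–Lagrange equations $k$ times in $t$. We obtain
$$\mathbf L\,U^{(k)}=\dot G_1+G_2.\tag{22}$$
Here $G_1\in\mathcal H'$ is integration against minus the $(\psi_t,\dot q)$ components of $r_{(k,0,0)}$, and $G_2\in\mathcal V'$ is given by its other components. So Lemma 7 controls $\|\partial_t^kz\|_{L^2}$.

To recover the space derivatives, set
$$n_j=\sum_{|\beta|=k-j}\|\partial_y^\beta\partial_t^jz\|_{L^2},\qquad\mathcal B_k=\mathcal D_{k-1}+\sum_{|\alpha|\le k}\|r_\alpha\|_{L^2}.$$
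For $j<k$, apply Lemma 8 with
$$l=k-j,\qquad w=\partial_t^j\psi,\qquad B=-\partial_t^j\Lambda_{\nabla\psi},\qquad F=\partial_t^j(\partial_t\Lambda_{\psi_t}-\Lambda_\psi).$$
Its hypotheses hold because $R_1=R_2=R_4=0$. Up to a component of some $r_\alpha$, the expression $\partial_y^\beta B-A\nabla\partial_y^\beta w$ equals $-\Lambda_{\nabla\psi\,\psi_t}\partial_y^\beta\partial_t^{j+1}\psi$, whose norm is at most $Cn_{j+1}$. The terms of order $k$ in $\|F\|_{H^{l-1}}$ also carry at least $j+1$ time derivatives of $z$. Hence
$$n_j\le C(n_{j+1}+\mathcal B_k),\qquad\text{and so}\qquad\mathcal D_k\le C(n_k+\mathcal B_k).\tag{23}$$

Bound $\mathcal B_k(t)$ by its initial value plus the integral of its derivative. Combining (21), (22), (23) and Lemma 7 gives
$$\mathcal D_m(t)^2\le C(\mathcal D_m(0))+\int_0^tC(\mathcal D_m),$$
$$\mathcal D_k(t)^2\le C(\mathcal D_k(0))+\int_0^tC(\mathcal D_{k-1})(1+\mathcal D_k^2)\qquad(k>m).$$

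By (12), the values $\mathcal D_m(0)$ are bounded along the sequence $U^\nu$. The first inequality then bounds $\mathcal D_m$ up to a time $T>0$ independent of $\nu$, as long as (20) holds. After decreasing $T$, the bound on $\|\partial_tz\|_{L^\infty}$ keeps the solutions strictly inside (20) for large $\nu$.

The second inequality bounds every higher norm of each $U^\nu$ on the same interval. If $U^\nu$ ceased to exist by time $T$, it would therefore extend smoothly to its final time, with a nondegenerate compatible state there. Theorem 1 and Lemma 5 would continue it smoothly. Thus $U^\nu$ exists on $[0,T]$ for all large $\nu$.

### Step 3. Convergence and uniqueness

The difference $W$ of two solutions in (20) satisfies $\mathbf LW=0$, with the forms averaged along the segment between the two solutions. These forms have the same symmetry, satisfy (13) and (14), and are Lipschitz in time when $\mathcal D_m$ is bounded.

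Lemma 7 therefore gives uniqueness in the class $\mathcal D_m\in L^\infty$, first locally in time and then by continuation. It also shows that $z^\nu$ is Cauchy in $C([0,T];L^2)$. By interpolation, $\partial_t^jz^\nu$ converges in $C([0,T];H^{s-j})$ for $j\le m-1$ and $s<m$.

The limit is a solution with $\mathcal D_m\in L^\infty$. At every time its state lies in $H^m$. That state satisfies the compatibility conditions up to order $m-1$, since the traces of these time derivatives converge.

### Step 4. Continuity in the top norm

Take any subsequence and any times $t_\nu\to0$, and write $\Delta f=f^\nu(t_\nu)-f^\nu(0)$. By Step 2, $\Delta z\to0$ uniformly. Also $\Delta r_\alpha\to0$ for $|\alpha|\le m$ and $\Delta\partial^\alpha z\to0$ for $|\alpha|<m$, both in $L^2$. In particular, the forms at $t_\nu$ and at $0$ have the same limit in norm, and $\Delta G_1,\Delta G_2\to0$.

Let $W=\partial_t^mU^\nu$. By (12), $(W,\dot W)(0)$ converges strongly in $\mathcal V\times\mathcal H$. Let $(W_*,W_*')$ be a weak limit point of $(\Delta W,\Delta\dot W)$ in that space. Since $|\Delta W|\le Ct_\nu$, we have $|W_*|=0$. Write (22) as
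$$\frac d{dt}\big(\mathfrak a(\dot W,\cdot)+\mathfrak b(\cdot,W)-G_1\big)=\mathfrak b(\dot W,\cdot)-\mathfrak c(W,\cdot)+G_2.$$

The right side is bounded in $\mathcal V'$. Integrating over $[0,t_\nu]$ gives $\mathfrak a(W_*',\cdot)+\mathfrak b(\cdot,W_*)=0$ on $\mathcal V$, and hence on $\mathcal H$ by density. The left side vanishes on the test function $W_*$, because $|W_*|=0$. Taking the difference between the times $t_\nu$ and $0$ gives $\mathfrak b(W_*',W_*)=\mathfrak c(W_*,W_*)$. Together these imply
$$\mathfrak a(W_*',W_*')+\mathfrak c(W_*,W_*)=0.$$
By (14), $W_*=0$ and $W_*'=0$.

By Lemma 7, $\Delta\mathfrak E\to0$. The weak convergence just proved shows that
$$\Delta\mathfrak E=\tfrac12\mathfrak a(\Delta\dot W,\Delta\dot W)+\tfrac12\mathfrak c(\Delta W,\Delta W)+\tfrac12C_*|\Delta W|^2+o(1).$$
So the convergence is strong, and $\Delta\partial_t^mz\to0$ in $L^2$.

Now apply Lemma 8 to $\Delta w,\Delta B,\Delta F$, as in the proof of (23), for $j=m-1,\dots,0$. The additional terms contain a factor $\Delta\Lambda_{zz}$, which tends to $0$ uniformly. Hence $\Delta z\to0$ in $H^m$. Since the subsequence and the times were arbitrary, weak lower semicontinuity shows that the limit solution satisfies $z(t)\to z^0$ in $H^m$ as $t\downarrow0$.

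By Step 3, we may restart at any time and identify the new solution with the old one. The equations are also invariant under $(t,\phi)\mapsto(-t,-\phi)$. Thus $z\in C([0,T];H^m)$.

Finally, the differentiated equations express $\partial_t^jz(t)$, for $j\le m$ and almost every $t$, through the recursion of Lemma 5 applied to the state at time $t$. By the continuity in (12), $\partial_t^jz\in C([0,T];H^{m-j})$. In particular $q\in C^{m+1}$. Since $v=(\nabla X)^{-T}\nabla\psi$ and $g\zeta=-\psi_t+X_t\cdot v-\frac12|v|^2$, this is the regularity stated in Theorem 2. ∎
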